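# A negative answer to Sambarino's question on Borel Anosov subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sambarino asked whether every Borel Anosov subgroup of $\mathrm{SL}(d,\mathbb R)$ is virtually a free group or a surface group. We show that the answer is no. For every closed orientable surface $S$ of genus at least two, $\pi_1S*\mathbb Z$ is isomorphic to a Zariski dense Borel Anosov subgroup of $\mathrm{SL}(7,\mathbb R)$. Seven is the smallest dimension in which a counterexample exists.

## 1. Introduction

Let $\sigma_1\ge\dots\ge\sigma_d$ denote singular values. A representation $\rho:\Gamma\to\mathrm{SL}(d,\mathbb R)$ of a finitely generated group is *$k$-Anosov* if there are $c,C>0$ with
$$\log\frac{\sigma_k(\rho(\gamma))}{\sigma_{k+1}(\rho(\gamma))}\ge c|\gamma|-C\qquad(\gamma\in\Gamma). \tag{1}$$
It is *Borel Anosov* if this holds for all $1\le k<d$. Two full flags $F,F'$ are *transverse* if $F^k\oplus F'^{\,d-k}=\mathbb R^d$ for all $k$.

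**Sambarino's question** [CT, §7]. Is every Borel Anosov subgroup of $\mathrm{SL}(d,\mathbb R)$ virtually free or virtually a closed surface group?

### Previous results

The answer is yes in the following cases:

- $d=3,4$, by Canary–Tsouvalas [CT];
- $d\equiv2\pmod 4$, by Tsouvalas [Ts];
- $d\equiv2,3,4,5,6\pmod 8$, by Dey [De], where $d=5$ rests on a computer check made with Su Ji Hong;
- subgroups of $\mathrm{Sp}(2n,\mathbb R)$, by Dey–Greenberg–Riestenberg [DGR].

For $d\equiv0,\pm1\pmod8$, Evans–Riestenberg [ER] constructed spheres of dimension greater than one consisting of pairwise transverse flags, including $3$-spheres for the split group $G_2$. These spheres are not obtained as limit sets, and they record the question as open in all these dimensions. Dey [De, §1.2] observed that a Borel Anosov surface group with a flag transverse to its whole limit set would give a counterexample.

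New Anosov surface groups have recently been found by Bronstein–Davalo [BD], Yao–Zhang [YZ] and Bronstein–Davalo–Li [BDL]. To my knowledge, every Borel Anosov subgroup of $\mathrm{SL}(d,\mathbb R)$ known so far is virtually a free or surface group.

### New results

Let $G\subset\mathrm{SO}(3,4)\subset\mathrm{SL}(7,\mathbb R)$ be the split real group of type $G_2$. A *surface group* will mean $\pi_1S$ with $S$ closed, orientable and of genus at least two.

**Theorem A.** Every surface group has a representation into $G$ that is Borel Anosov in $\mathrm{SL}(7,\mathbb R)$ and admits a full flag transverse to every flag of its limit set.

**Theorem B.** Every free product of finitely many surface groups and infinite cyclic groups is isomorphic to a Borel Anosov subgroup of $\mathrm{SL}(7,\mathbb R)$ contained in $G$. Each group $\pi_1S*\mathbb Z$ is also isomorphic to a Zariski dense Borel Anosov subgroup of $\mathrm{SL}(7,\mathbb R)$.

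The group $\pi_1S*\mathbb Z$ contains a surface group and has infinitely many ends. It is therefore neither virtually free nor virtually a surface group, and **Sambarino's question has a negative answer**. By the results above, $7$ is the least dimension in which this happens.

I do not decide the individual dimensions $d\ge8$ with $d\equiv0,\pm1\pmod 8$, nor whether one-ended counterexamples exist.

### Method and credit

The formulation of Lemma 2 draws on an idea of Davalo–Riestenberg [DR, §§4.2, 5.3]. Nested half-spaces along geodesics force a dichotomy: a Busemann function decreases at a definite rate until it turns, and then increases at a definite rate. This keeps Cartan projections linearly far from a family of hyperplanes, which is their *$\omega$-undistorted* condition. For the first fundamental weight $\omega_1$, the half-spaces are bounded by quadrics in projective space, and the conclusion is that no singular value is near $1$.

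In odd dimension no non-elementary group is $\omega_1$-undistorted [DR, §2.3]. We apply a similar mechanism after rescaling by a scalar cocycle that moves the desired gap to $1$ (Section 3). This infinitesimal version is a quadratic cone criterion of the kind used by Lewowicz and Wojtkowski in smooth dynamics.

We deform a Fuchsian representation with $\sigma_1=\sigma_2$. The first-order term of the deformation preserves a certain quadric, and the second-order term pushes it strictly inward (Sections 4 and 5). The positivity needed is the Weil–Petersson convexity of length, due to Wolpert [Wp] and Wolf [Wf]. Yao–Zhang [YZ] also open a gap by a second variation, in a situation where the first variation vanishes.

The quadrics also locate the limit set. A Kirszbraun-type convexity argument then produces a transverse flag (Section 6), and a combination theorem finishes the proof (Section 7).

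The choice of $G_2$ was suggested by [ER]. The paper [BDL] uses nested cones too, and mentions parallel work on Anosov surface groups in $G_2$ that I have not seen. In Theorem A, I claim novelty only for the transverse flag.

### Results we quote

**(Q1) Limit maps** [GW, KLP1, KLP2, BPS]. Being Borel Anosov is an open condition. If $\rho$ is Borel Anosov, then $\Gamma$ is hyperbolic and there is a continuous equivariant map $\xi:\partial\Gamma\to\mathrm{Flag}(\mathbb R^d)$ sending distinct points to transverse flags. Its image is the *limit set*. If $\gamma_n\to a$ and $\gamma_n^{-1}\to b$ with $a,b\in\partial\Gamma$, then:

- the flag of left singular vectors of $\rho(\gamma_n)$ tends to $\xi(a)$;
- $\rho(\gamma_n)P\to\xi^k(a)$, uniformly on compact sets of $k$-planes $P$ transverse to $\xi^{d-k}(b)$.

**(Q2) Combination** [DK, Theorem A]. Let $C,C'\subset\mathrm{Flag}(\mathbb R^d)$ be compact sets with nonempty interior, with every flag of $C$ transverse to every flag of $C'$. Let $H,H'$ be Borel Anosov subgroups such that $\gamma C'\subset\operatorname{int}C$ for $1\ne\gamma\in H$ and $\gamma'C\subset\operatorname{int}C'$ for $1\neq\gamma'\in H'$. Then $\langle H,H'\rangle\cong H*H'$ is Borel Anosov, and its limit set lies in $C\cup C'$.

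**(Q3) Smoothness** [Go]. Let $S$ have genus $n$. The relator map $G^{2n}\to G$ is a submersion at every representation of $\pi_1S$ whose centralizer in the Lie algebra of $G$ is zero.

## 2. A model of $G_2$

Let $L=\mathrm{PSL}(2,\mathbb R)$. Its Lie algebra $\mathfrak s$ has a basis $X,Y,T$ with
$$[T,X]=Y,\qquad [T,Y]=-X,\qquad [X,Y]=-T,$$
where $T$ generates $\mathrm{PSO}(2)$. Put $N_\pm=T\mp Y$, so that $[X,N_\pm]=\pm N_\pm$.

Let $\kappa$ be the invariant form for which this basis is orthogonal, with $\kappa(T,T)=1$ and $\kappa(X,X)=\kappa(Y,Y)=-1$. Then
$$[a,[b,c]]=\kappa(a,c)b-\kappa(a,b)c. \tag{2}$$
Extend $\kappa$ and the bracket complex bilinearly to $W=\mathfrak s\otimes\mathbb C$. Let $\mathrm{SU}(1,2)$ be the special unitary group of the Hermitian form $\kappa(v,\bar w)$. It contains $\mathrm{Ad}(L)$.

Let $V=W\oplus\mathbb R\mathbf 1$, a real vector space of dimension $7$, with the form of signature $(3,4)$
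$$\langle v+c\mathbf 1,\,w+c'\mathbf 1\rangle=\operatorname{Re}\kappa(v,\bar w)+cc'.$$
The group $\mathrm{SU}(1,2)$ acts on $V$, fixing $\mathbf 1$. For $a\in W$ define $D_a\in\mathfrak{so}(V)$ by
$$D_av=[\bar a,\bar v]-2\operatorname{Re}\kappa(v,\bar a)\,\mathbf 1\quad(v\in W),\qquad D_a\mathbf 1=2a.$$
Since $\kappa(w,[a,v])$ is a complex volume form, $gD_ag^{-1}=D_{ga}$ for $g\in\mathrm{SU}(1,2)$.

By (2),
$$D_aD_bv=\kappa(\bar a,v)b-\kappa(\bar a,b)v-4\operatorname{Re}\kappa(v,\bar b)\,a-2\operatorname{Re}\kappa(v,[a,b])\,\mathbf 1 .$$
Also $D_aD_b\mathbf 1=2[\bar a,\bar b]-4\operatorname{Re}\kappa(b,\bar a)\mathbf 1$. Antisymmetrizing gives
$$[D_a,D_b]=2D_{[\bar a,\bar b]}+E_{a,b}, \tag{3}$$
where $E_{a,b}\in\mathfrak{su}(1,2)$ is
$$E_{a,b}v=3\kappa(v,\bar a)b-3\kappa(v,\bar b)a+\big(\kappa(a,\bar b)-\kappa(\bar a,b)\big)v .$$

Thus $\mathfrak g=\mathfrak{su}(1,2)\oplus\{D_a:a\in W\}$ is a $14$-dimensional subalgebra of $\mathfrak{so}(V)$. It acts irreducibly on $V\otimes\mathbb C$, so it is semisimple. Its complexification is the classical model $\mathfrak{sl}_3\oplus\mathbb C^3\oplus(\mathbb C^3)^*$ of $\mathfrak g_2$ [FH, Lecture 22]. Let $G\subset \mathrm{SO}(V)$ be the corresponding connected group.

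### Singular values and flags

Give $V$ the Euclidean product $v\cdot w$ with orthonormal basis $T,iT,X,iX,Y,iY,\mathbf 1$. The transpose of $g\in G$ is $\tau g^{-1}\tau$, where $\tau=\mathrm{Ad}(\exp\pi T)\in G$. So $G$ is closed under transposition.

The commuting symmetric operators $\operatorname{ad}X$ and $D_X$ span a Cartan subspace. The operator $\alpha\operatorname{ad}X+\beta D_X$ has the following eigenvectors and eigenvalues.

| $N_+$ | $iN_+$ | $X+\mathbf 1$ | $iX$ | $X-\mathbf 1$ | $iN_-$ | $N_-$ |
|---|---|---|---|---|---|---|
| $\alpha+\beta$ | $\alpha-\beta$ | $2\beta$ | $0$ | $-2\beta$ | $-\alpha+\beta$ | $-\alpha-\beta$ |

The region $\alpha\ge3\beta\ge0$ is a Weyl chamber. Let $F_0$ be the flag defined by this ordered basis. Then $\mathcal F=G\cdot F_0\subset\mathrm{Flag}(V)$ is the full flag manifold of $G$. It is compact and connected, and $F^{7-k}=(F^k)^\perp$ for $F\in\mathcal F$.

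**Lemma 1.**

(a) A representation into $G$ that is $1$-Anosov and $2$-Anosov is Borel Anosov, and its limit set lies in $\mathcal F$.

(b) Flags $F,F'\in\mathcal F$ are transverse if and only if $\langle\cdot,\cdot\rangle$ pairs $F^k$ with $F'^{\,k}$ nondegenerately for $k=1,2$. In that case they are the attracting and repelling flags of an element of $G$.

(c) The map $F\mapsto F^1$ from $\mathcal F$ to the space of null lines of $V$ is open. For every nonzero null vector $n\in W$, some $F\in\mathcal F$ has $F^1=\mathbb Rn$ and $F^2=\mathbb Cn$.

*Proof.* (a) Every difference of consecutive eigenvalues in the table equals $2\beta$ or $\alpha-3\beta$, and these are the first two differences. Apply the Cartan decomposition of $G$ and (Q1).

(b) By the Bruhat decomposition we may assume $F=F_0$ and $F'=wF_0$, with $w$ in the Weyl group. The two pairing conditions say that $w$ sends each of the weights $\alpha+\beta$ and $\alpha-\beta$ to its negative. This means $w=-1$, in which case $F'$ is the flag of the reversed basis.

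(c) The group $\mathrm{SU}(1,2)$ is transitive on nonzero null vectors of $W$. This gives the second assertion, and shows that $\dim\mathfrak{su}(1,2)N_+=5$. Since $D_TN_+\notin W$, we get $\mathfrak gN_+=N_+^\perp$. Hence $F\mapsto F^1$ is a submersion. ∎

### A homomorphism of 2-jets

For a Lie group $H$ with Lie algebra $\mathfrak h$, let $\widehat H$ be the group of $2$-jets at $\varepsilon=0$ of curves in $H$. Its Lie algebra is $\widehat{\mathfrak h}=\mathfrak h\otimes\mathbb R[\varepsilon]/(\varepsilon^3)$. The group $\widehat H$ is the semidirect product of $H$ with a simply connected nilpotent group.

Define linear maps $\mathfrak s\to\mathfrak g$ by
$$\iota_0a=\operatorname{ad}a,\qquad \iota_1a=D_{ia},\qquad \iota_2a=3\operatorname{ad}a-2D_a .$$
Equivariance gives $[\iota_0a,\iota_kb]=\iota_k[a,b]$. Equations (2) and (3) give $[\iota_1a,\iota_1b]=\iota_2[a,b]$. Therefore
$$a_0+\varepsilon a_1+\varepsilon^2a_2\longmapsto\iota_0a_0+\varepsilon\,\iota_1a_1+\varepsilon^2\iota_2a_2$$
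is a homomorphism of real Lie algebras $\widehat{\mathfrak s}\to\widehat{\mathfrak g}$. Since $\iota_0$ integrates to $\mathrm{Ad}:L\to G$ and $\pi_1\widehat L=\pi_1L$, it integrates to a homomorphism
$$\widehat\iota:\widehat L\to\widehat G. \tag{4}$$

## 3. Nested quadrics

Fix a hyperbolic structure on $S$, so that $\Gamma=\pi_1S\subset L$ and $\Gamma\backslash L=T^1S$. The geodesic flow is $g\mapsto g_t=g\exp(tX)$. Let $g^+\in\partial\Gamma$ be its forward endpoint.

In Sections 3–5 a prime denotes differentiation along this flow. A map $\phi$ on $L$ is *flow-$C^1$* if $\phi$ is continuous and $\phi'$ exists and is continuous.

**Lemma 2.** Let $\rho:\Gamma\to\mathrm{SL}(V)$ be a representation. Let $f:L\to\mathrm{GL}(V)$ be flow-$C^1$ with $f(\gamma g)=\rho(\gamma)f(g)$, and put $A=f^{-1}f'$. Let $Q$ be a quadratic form of signature $(k,7-k)$, and $\lambda$ a continuous function on $\Gamma\backslash L$. Suppose that
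$$Q(A(g)v,v)-\lambda(g)Q(v)>0\qquad(g\in L,\ v\ne0). \tag{5}$$
Then $\rho$ is $k$-Anosov. If $\rho$ is Borel Anosov, then $\xi^k(g^+)\subset f(g)\{Q\ge0\}$ for all $g\in L$.

*Proof.* Fix $g$ and set
$$M_t=\exp\Big(-\int_0^t\lambda(g_s)\,ds\Big)f(g)^{-1}f(g_t),\qquad v_t=M_t^{-1}v .$$
Then $\frac d{dt}v_t=-(A(g_t)-\lambda(g_t))v_t$. The map $A$ is $\Gamma$-invariant. So (5) and compactness give $c>0$, independent of $g$ and $v$, with
$$\tfrac d{dt}Q(v_t)\le-2c\,|Q(v_t)| .$$
In particular, the cones $f(g_t)\{Q\ge0\}$ shrink as $t$ increases. For $t\geq0$ we also get the dichotomy
$$Q(v_t)>0\ \Rightarrow\ Q(v)\ge e^{2ct}Q(v_t),\qquad\quad Q(v)<0\ \Rightarrow\ |Q(v_t)|\ge e^{2ct}|Q(v)| .$$

Thus, for a uniform constant $C$, the map $M_t$ expands a fixed $Q$-positive $k$-plane by at least $C^{-1}e^{ct}$. Likewise $M_t^{-1}$ expands a fixed $Q$-negative $(7-k)$-plane by at least $C^{-1}e^{ct}$. Hence
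$$\sigma_k(M_t)\ge C^{-1}e^{ct},\qquad \sigma_{k+1}(M_t)\le Ce^{-ct}.$$
This is the $\omega_1$-undistorted inequality of [DR] for the rescaled cocycle.

Write $\gamma\in\Gamma$ as $g\exp(tX)h^{-1}$ with $g,h\in\mathrm{PSO}(2)$ and $t\ge0$. Then $t$ is coarsely comparable to $|\gamma|$, and $M_t$ is a scalar multiple of $f(g)^{-1}\rho(\gamma)f(h)$. This proves (1).

For the last assertion, take any $g$ and write $g_n=\gamma_nh_n$ with $\gamma_n\in\Gamma$ and $h_n$ bounded. Then $\gamma_n\to g^+$. Along a subsequence, $h_n\to h$ and $\gamma_n^{-1}\to b\in\partial\Gamma$. Choose a $k$-plane $P$ transverse to $\xi^{7-k}(b)$ such that $Q$ is positive definite on $f(h)^{-1}P$. For large $n$,
$$\rho(\gamma_n)P\subset f(g_n)\{Q\ge0\}\subset f(g)\{Q\ge0\}.$$
By (Q1), $\rho(\gamma_n)P\to\xi^k(g^+)$. ∎

## 4. The deformation

The next lemma is a pointwise form of the Wolpert–Wolf convexity theorem. We prove it directly.

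**Lemma 3.** There are a homomorphism $j:\Gamma\to\widehat L$ and a flow-$C^1$ map $h:L\to\widehat L$ such that $h(g)\equiv g\pmod\varepsilon$, $h(\gamma g)=j(\gamma)h(g)$, and
$$h^{-1}h'=(1+\varepsilon x+\varepsilon^2y)X,$$
where $x,y$ are continuous functions on $\Gamma\backslash L$ and $y>0$ everywhere.

*Proof.* **Step 1: a flat form.** View $\Gamma\backslash L$ as the bundle of oriented orthonormal frames $(e_1,e_2)$ of $S$. The left-invariant fields $\partial_X,\partial_Y$ are the horizontal lifts of $e_1,e_2$, and $\partial_T$ rotates the frame.

Let $q$ be the real part of a nonzero holomorphic quadratic differential. It is a traceless symmetric Codazzi tensor. So $p=q(e_1,e_1)$ and $r=q(e_1,e_2)$ satisfy
$$\partial_Tp=2r,\quad \partial_Tr=-2p,\quad \partial_Xr=\partial_Yp,\quad \partial_Xp=-\partial_Yr .$$
The function $p^2+r^2$ descends to $S$. Let $u$ be the solution on $S$ of
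$$(2-\Delta)u=p^2+r^2,\qquad \Delta=\partial_X^2+\partial_Y^2 .$$
By the strong maximum principle, $u>0$.

Define a $\Gamma$-invariant $\widehat{\mathfrak s}$-valued $1$-form $\theta$ on $L$ by its values on the three fields:
$$\begin{aligned}
\theta_X&=X+\varepsilon(pX+rY)+\varepsilon^2\big(uX-(\partial_Yu)T\big),\\
\theta_Y&=Y+\varepsilon(rX-pY)+\varepsilon^2\big(uY+(\partial_Xu)T\big),\\
\theta_T&=T .
\end{aligned}$$
We check the Maurer–Cartan equation. Two of its components are
$$\partial_T\theta_X-\theta_Y+[T,\theta_X]=0,\qquad \partial_T\theta_Y+\theta_X+[T,\theta_Y]=0 .$$
They follow from the formulas for $\partial_Tp$ and $\partial_Tr$, together with $\partial_Tu=0$, $\partial_T\partial_Xu=\partial_Yu$ and $\partial_T\partial_Yu=-\partial_Xu$. The third component is
$$\begin{aligned}
\partial_X\theta_Y-\partial_Y\theta_X+T+[\theta_X,\theta_Y]
={}&\varepsilon\big((\partial_Xr-\partial_Yp)X-(\partial_Xp+\partial_Yr)Y\big)\\
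&+\varepsilon^2(\Delta u-2u+p^2+r^2)T,
\end{aligned}$$
which vanishes.

The loop $\mathrm{PSO}(2)$ generates $\pi_1L$, and it has trivial holonomy because $\theta_T=T$. So there is $h:L\to\widehat L$ with $h^{-1}dh=\theta$ and $h(1)=1$. It satisfies $h(g)\equiv g\pmod \varepsilon$, and it is equivariant for the homomorphism $j=h|_\Gamma$.

**Step 2: changes of gauge.** For a flow-$C^1$ map $b:\Gamma\backslash L\to\mathfrak s$, put $\delta b=b'+[X,b]$. Write $h^{-1}h'=X+\varepsilon a_1+\varepsilon^2a_2$. Replacing $h$ by $h\exp(\varepsilon b)$ keeps $j$ and replaces $(a_1,a_2)$ by
$$\big(a_1+\delta b,\ \ a_2+[a_1,b]+\tfrac12[\delta b,b]\big).$$
Let $\phi(g)=\frac12\int_{\mathbb R}e^{-|t|}r(g_t)\,dt$, so that $\phi-\phi''=r$. Take $b=\phi'Y+\phi T$. Then $\delta b=-rY$. The new $a_1$ is $pX$, and the new $a_2$ has the form
$$(u+\tfrac12r\phi)X+m_+N_++m_-N_-$$
with $m_\pm$ continuous on $\Gamma\backslash L$.

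Next, replacing $h$ by $h\exp(\varepsilon^2b_2)$ adds $\delta b_2$ to $a_2$. Take $b_2=\frac12\phi\phi'X+\psi_+N_++\psi_-N_-$, where
$$\psi_\pm(g)=\mp\int_0^\infty e^{-t}m_\pm(g_{\mp t})\,dt .$$
These functions solve $\psi_\pm'\pm\psi_\pm=-m_\pm$. So $a_2$ becomes $yX$, with
$$y=u+\tfrac12(\phi-\phi'')\phi+\tfrac12(\phi\phi')'=u+\tfrac12(\phi^2+\phi'^{\,2})>0 .$$
Set $x=p$. ∎

**Proposition 4.** For small $\varepsilon$ there are representations $\rho_\varepsilon:\Gamma\to G$ and $\rho_\varepsilon$-equivariant flow-$C^1$ maps $f_\varepsilon:L\to\mathrm{GL}(V)$ with the following properties. As $\varepsilon\to0$, we have $f_\varepsilon\to\mathrm{Ad}$ uniformly on compact sets. Uniformly on $L$,
$$A_\varepsilon:=f_\varepsilon^{-1}f_\varepsilon'=\iota_0X+\varepsilon x\,\iota_1X+\varepsilon^2y\,\iota_2X+O(\varepsilon^3). \tag{6}$$

*Proof.* Using (4), put $\widehat\rho=\widehat\iota\circ j$ and $\widehat f=\widehat\iota\circ h$. Modulo $\varepsilon^3$, the map $\widehat f$ is $\widehat\rho$-equivariant and satisfies (6).

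The constant term of $\widehat\rho$ is $\rho_0=\mathrm{Ad}|_\Gamma$. The group $L$ fixes no nonzero vector in $\{D_a\}\cong\mathfrak s\oplus\mathfrak s$. By Schur's lemma it fixes none in $\mathfrak{su}(1,2)$. Since $\Gamma$ is Zariski dense in $L$, (Q3) applies at $\rho_0$.

In suitable local coordinates the relator map is therefore a linear projection. Hence every $2$-jet at $\rho_0$ that satisfies the relation is the jet of a smooth curve of representations. Let $\rho_\varepsilon$ be such a curve with jet $\widehat\rho$.

Regard $\widehat f$ as a matrix-valued polynomial of degree at most two in $\varepsilon$. Choose $\chi\in C_c^\infty(L)$ with $\sum_\gamma\chi(\gamma^{-1}g)=1$, and set
$$f_\varepsilon(g)=\sum_{\gamma\in\Gamma}\chi(\gamma^{-1}g)\,\rho_\varepsilon(\gamma)\,\widehat f(\gamma^{-1}g).$$
This map is exactly $\rho_\varepsilon$-equivariant. On a compact set the sum is finite, and both $f_\varepsilon-\widehat f$ and its flow derivative are $O(\varepsilon^3)$. So for small $\varepsilon$, the map $f_\varepsilon$ is invertible and satisfies (6) on a compact fundamental set. By equivariance the same holds everywhere. ∎

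## 5. The deformation is Borel Anosov

For $\vartheta\in\mathbb R/2\pi\mathbb Z$ put $\nu_\vartheta=T+\cos\vartheta\,Y+\sin\vartheta\,X$. There is a unique $g\in\mathrm{PSO}(2)$ with $\mathrm{Ad}(g)N_+=\nu_\vartheta$. We identify $\vartheta$ with $g^+$, which parametrizes $\partial\Gamma$. Let $I$ be the quarter circle
$$I=\{s\in\mathbb C:\ |s|=1,\ \operatorname{Im}s\ge|\operatorname{Re}s|\}.$$

**Proposition 5.** For all small $\varepsilon>0$, the representation $\rho_\varepsilon$ is Borel Anosov. As $\varepsilon\to0^+$, its limit map $\xi_\varepsilon$ satisfies, uniformly in $\vartheta$,
$$\operatorname{dist}\big(\xi^1_\varepsilon(\vartheta),\{\mathbb Rs\nu_\vartheta:s\in I\}\big)\to0,\qquad \xi^2_\varepsilon(\vartheta)\to\mathbb C\nu_\vartheta .$$

*Proof.* Write $v=sN_++v_*$, with $s\in\mathbb C$ and $v_*\in V_*=\mathbb CX\oplus\mathbb R\mathbf 1\oplus\mathbb CN_-$. The operators $\iota_kX$ commute with $\iota_0X$, so they preserve $\mathbb CN_+$ and $V_*$.

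On $V_*$, the operator $\iota_0X$ is symmetric with eigenvalues $0$ and $-1$. On $\mathbb CN_+$, the definitions give
$$\iota_0X:s\mapsto s,\qquad \iota_1X:s\mapsto-i\bar s,\qquad \iota_2X:s\mapsto3s-2\bar s .$$
Put $\lambda=1+3\varepsilon^2y$. The main part of (6) sends $s$ to
$$\tilde s=\lambda s-i\varepsilon x\bar s-2\varepsilon^2y\bar s .$$
The key identity is
$$-\operatorname{Re}(s\tilde s)=-\lambda\operatorname{Re}(s^2)+2\varepsilon^2y|s|^2. \tag{7}$$
The first-order term, whose sign we do not control, has dropped out.

Fix $R\ge1$ and consider the forms
$$Q_1(v)=-\operatorname{Re}(s^2)-R|v_*|^2,\qquad Q_2(v)=|s|^2-R|v_*|^2 .$$
Their signatures are $(1,6)$ and $(2,5)$. By (6) and (7), with constants depending on $R$,
$$\begin{aligned}
Q_1(A_\varepsilon v,v)-\lambda Q_1(v)&\ge2\varepsilon^2y|s|^2+R(1-O(\varepsilon))|v_*|^2-O(\varepsilon^3)|v|^2,\\
Q_2(A_\varepsilon v,v)-\tfrac12Q_2(v)&\ge\tfrac12\big(|s|^2+R|v_*|^2\big)-O(\varepsilon)|v|^2 .
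\end{aligned}$$
Since $\min y>0$, both right sides are positive definite for $0<\varepsilon<\varepsilon(R)$. By Lemma 2, $\rho_\varepsilon$ is $1$-Anosov and $2$-Anosov. By Lemma 1(a), it is Borel Anosov.

Lemma 2 also gives $\xi_\varepsilon^k(g^+)\subset f_\varepsilon(g)\{Q_k\ge0\}$ for $k=1,2$. On both cones $|v_*|\le R^{-1/2}|s|$, and on the first $|\operatorname{Im}s|\ge|\operatorname{Re}s|$. Finally, $f_\varepsilon\to\mathrm{Ad}$ uniformly on $\mathrm{PSO}(2)$. Since $R$ is arbitrary, the two limits follow. ∎

## 6. A transverse flag: proof of Theorem A

Split $V=V^+\oplus V^-$, where $V^+=\mathbb CT\oplus\mathbb R\mathbf 1$ and $V^-=\mathbb CX\oplus\mathbb CY$. Then
$$\langle v,w\rangle=v^+\!\cdot w^+-v^-\!\cdot w^- .$$
Consider the null vector $n_0=iT+Y\in W$. For $s\in I$,
$$\langle iT,s\nu_\vartheta\rangle=\operatorname{Im}s\ge\tfrac1{\sqrt2},\qquad |\langle Y,s\nu_\vartheta\rangle|=|\operatorname{Re}s\,\cos\vartheta|\le\tfrac1{\sqrt2}. \tag{8}$$
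Thus $\langle n_0,s\nu_\vartheta\rangle\ge0$. Equality can occur, so Proposition 5 alone does not give transversality. The next lemma deals with this.

**Lemma 6.** Let $\eta>0$. For all sufficiently small $\varepsilon>0$ there is a null vector $n$ with $|n-n_0|^2\le2\eta$ that is orthogonal to none of the lines $\xi_\varepsilon^1(\vartheta)$.

*Proof.* The lines $\xi^1_\varepsilon(\vartheta)$ are null. By Proposition 5 and (8), for small $\varepsilon$ each has a unique generator $\ell_\vartheta$ with
$$|\ell_\vartheta^+|=|\ell_\vartheta^-|=1,\qquad\langle iT,\ell_\vartheta\rangle>0 .$$
It depends continuously on $\vartheta$. Moreover $\ell_\vartheta=s_\vartheta\nu_\vartheta+o(1)$ for some $s_\vartheta\in I$, uniformly as $\varepsilon\to0$.

**Step 1: $\langle\ell_\vartheta,\ell_\varphi\rangle>0$ for $\vartheta\ne\varphi$.** These numbers are nonzero by transversality of the limit map. They all have the same sign, because the space of ordered pairs of distinct points of a circle is connected.

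Among the three points $s_0,s_{2\pi/3},s_{4\pi/3}$ of $I$, two make an angle at most $\pi/4$. For that pair,
$$\langle\ell_\vartheta,\ell_\varphi\rangle=\operatorname{Re}(s_\vartheta\bar s_\varphi)\big(1-\cos(\vartheta-\varphi)\big)+o(1)\ge\tfrac3{2\sqrt2}+o(1)>0 .$$

**Step 2: a solution in the unit ball.** Consider the convex set
$$\mathcal C=\{w\in V^+:\ \langle w+Y,\ell_\vartheta\rangle>0\text{ for all }\vartheta\}.$$
We claim that it meets the closed unit ball of $V^+$.

Let $\mathcal K$ be the convex hull of the vectors $\ell_\vartheta$, which is compact. If $m\in\mathcal K$ is not one of the $\ell_\vartheta$, then Step 1 gives $\langle m,m\rangle>0$. Hence $|m^+|>|m^-|\ge Y\cdot m^-$. If $m=\ell_\vartheta$, then (8) gives $Y\cdot m^-\le1/\sqrt2+o(1)<1=|m^+|$. By the minimax theorem,
$$\max_{|w|\le1}\ \min_{m\in\mathcal K}\ \langle w+Y,m\rangle=\min_{m\in\mathcal K}\big(|m^+|-Y\cdot m^-\big)>0 .$$
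So there is $w_0\in\mathcal C$ with $|w_0|\le1$.

**Step 3: a solution on the unit sphere near $iT$.** Put $w_1=(1+\eta)iT$. By (8), $\langle w_1+Y,\ell_\vartheta\rangle\ge\eta/\sqrt2+o(1)$. So $w_1\in\mathcal C$ for small $\varepsilon$.

Let $w$ be the first point of the segment from $w_1$ to $w_0$ that lies in the closed unit ball. Then $w\in\mathcal C$, $|w|=1$ and $(w_1-w)\cdot w\ge0$. The last inequality says $iT\cdot w\ge1/(1+\eta)$, which gives $|w-iT|^2\le2\eta$. The vector $n=w+Y$ is null and has the required properties. ∎

*Proof of Theorem A.* By Lemma 1(c), there is $F_*\in\mathcal F$ with $F_*^1=\mathbb Rn_0$ and $F_*^2=\mathbb Cn_0$. Since
$$\kappa(n_0,\nu_\vartheta)=i-\cos\vartheta\ne0,$$
the form $\langle\cdot,\cdot\rangle$ pairs $\mathbb Cn_0$ nondegenerately with every $\mathbb C\nu_\vartheta$.

By compactness and Proposition 5, there are a neighbourhood $U\subset\mathcal F$ of $F_*$ and $\varepsilon_0>0$ with the following property. For $F\in U$ and $0<\varepsilon<\varepsilon_0$, the plane $F^2$ pairs nondegenerately with every $\xi^2_\varepsilon(\vartheta)$.

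By Lemma 1(c), we can choose $\eta$ so small that every null vector $n$ with $|n-n_0|^2\le2\eta$ spans $F^1$ for some $F\in U$. Take $0<\varepsilon<\varepsilon_0$ small enough for Lemma 6. Let $n$ be the vector it provides, and choose $F\in U$ with $F^1=\mathbb Rn$. By Lemma 1(b), $F$ is transverse to every $\xi_\varepsilon(\vartheta)$. ∎

## 7. Free products: proof of Theorem B

Call a subgroup of $G$ *extendable* if it is torsion-free, non-elementary and Borel Anosov, and some flag of $\mathcal F$ is transverse to its whole limit set. Anosov representations have finite kernel. So Section 6 realizes every surface group as an extendable subgroup.

**Lemma 7.** If $H_1$ and $H_2$ are extendable, then $H_1*H_2$ is isomorphic to an extendable subgroup.

*Proof.* Let $\Lambda_i$ be the limit set of $H_i$. Let $O_i\subset\mathcal F$ be the nonempty open set of flags transverse to all of $\Lambda_i$.

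For $1\ne\gamma\in H_i$, the flags $F\in\mathcal F$ that are not transverse to $\gamma F$ form a closed real analytic subset. This subset omits every limit flag not fixed by $\gamma$. Since $\mathcal F$ is connected, it is nowhere dense. By Baire's theorem we can choose $F_i\in O_i$ transverse to $\gamma F_i$ for all $1\ne\gamma\in H_i$, with $F_1$ transverse to $F_2$.

By (Q1), the set $\Lambda_i\cup(H_i\setminus\{1\})F_i$ is compact, and all its flags are transverse to $F_i$. In $\mathrm{Flag}(V)$, choose a compact neighbourhood $C_i$ of this set and a compact neighbourhood $B_i$ of $F_i$, with every flag of $C_i$ transverse to every flag of $B_i$.

By (Q1), $\gamma B_i\subset\operatorname{int}C_i$ for all but finitely many $\gamma\in H_i$. After shrinking $B_i$, this holds for all $\gamma\ne1$. Choose also $F_3\in\mathcal F\cap B_1$ transverse to $F_1$.

By Lemma 1(b), some element of $G$ has attracting flag $F_1$ and repelling flag $F_2$. A high power $g$ of it satisfies
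$$gC_2\subset B_1,\qquad g^{-1}C_1\subset B_2,$$
and makes every flag of $gC_2$ transverse to $F_3$.

The sets $C=C_1$ and $C'=gC_2$ are then transverse to each other. For nontrivial $\gamma_i\in H_i$,
$$\gamma_1C'\subset\gamma_1B_1\subset\operatorname{int}C,\qquad g\gamma_2g^{-1}C\subset g\gamma_2B_2\subset\operatorname{int}C' .$$
By (Q2), the group $\langle H_1,gH_2g^{-1}\rangle\cong H_1*H_2$ is Borel Anosov, with limit set in $C\cup C'$. The flag $F_3$ is transverse to every flag of $C\cup C'$. ∎

By induction, every finite free product of surface groups is isomorphic to a Borel Anosov subgroup contained in $G$. Replacing some factors by infinite cyclic subgroups of them gives an undistorted subgroup, which inherits (1). This proves the first assertion of Theorem B.

For Zariski density, start with a Borel Anosov representation $\rho$ of $\pi_1S*\langle t\rangle$. Choose $Z\ne0$ in the Lie algebra of the Zariski closure of $\rho(\pi_1S)$. Since $Z$ is traceless, it is not scalar. So all its off-diagonal entries are nonzero in a generic basis.

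The element $\rho(t)$ has real eigenvalues of distinct moduli. Perturb it in $\mathrm{SL}(7,\mathbb R)$ so that its eigenbasis is generic in this sense and six of its eigenvalues are multiplicatively independent. By (Q1), the new representation is Borel Anosov. It is faithful because the group is torsion-free.

In the new eigenbasis, the Lie algebra of the Zariski closure contains all traceless diagonal matrices, and it contains $Z$. It therefore contains every root space, and equals $\mathfrak{sl}(7,\mathbb R)$. This completes the proof of Theorem B. ∎

**Remark.** The simple roots of $G_2$, $\mathrm{SO}(3,4)$ and $\mathrm{SO}(4,4)$ all restrict to $2\beta$ or $\alpha-3\beta$ on our Weyl chamber. So the subgroups of $G$ in Theorem B are Borel Anosov in each of these three split groups. The version of Sambarino's question for general groups, stated in [ER], therefore has a negative answer for them too.
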